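\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\AF}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\map}{\dashrightarrow}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\mrc}{\operatorname{mrc}}
\newcommand{\cg}{\operatorname{cg}}

\begin{document}

\title[Birational maps and centres of large gonality]
{Birational maps \\ and \\ centres of large gonality}
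\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

The quadratic transformation of the plane
$$
(x:y:z)\mapsto (yz:zx:xy)
$$
blows up three points and then contracts three lines to three points.
Any birational self-map of a smooth, complex, projective variety can be
factored in a similar way into blow-ups and blow-downs with smooth
centres \cite{akmw}. This gives two lists of centres, and one would like
to know if they agree.

For $\PP^3$, the two lists contain the same curves of positive genus,
since these can be read off from intermediate Jacobians \cite{cg}.
For $\PP^4$, there is a Cremona transformation that blows up one K3 surface
and contracts a divisor onto a different one \cite{hl}. Starting with
dimension 4, the centres that fail to cancel do not even form a bounded
family \cite{ls25}. The problem is thus to find out which centres are
intrinsic. We prove that, in every dimension and in every codimension,
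all centres that are far enough from being uniruled are.

The {\it covering gonality} $\cg(R)$ of a positive dimensional variety $R$
is the least $c$ such that a very general point of $R$ lies on a curve whose
normalization has gonality $\leq c$. For instance, a smooth hypersurface
of degree $d$ in $\PP^{r+1}$ has covering gonality at least $d-r$ \cite{bdelu}.
Let $\mrc(E)$ denote the base of the maximal rationally connected
fibration of a variety $E$. If $E$ is the exceptional divisor over a
smooth centre $Z$, then $\mrc(E)=\mrc(Z)$.

\begin{thm}\label{main.thm}
For every $n$ there is a number $N(n)$ with the following property.
Let $\phi$ be a birational self-map of a normal, projective, rationally
connected, complex variety of dimension $n$, and let $R$ be a variety with
$\cg(R)>N(n)$. Then $\phi$ and $\phi^{-1}$ contract the same number of
divisors $E$ such that $\mrc(E)$ is birational to $R$.
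\end{thm}

Behind this is an invariant of the varieties themselves.
Set $e_R(E)=1$ if $\mrc(E)$ is birational to $R$, and $e_R(E)=0$ otherwise.
For a dense open subset $U\subset X$, let $e_R(X,U)$ be the sum of $e_R(E)$
over the codimension 1 irreducible components $E$ of $X\setminus U$.

\begin{thm}\label{psi.thm}
If $\cg(R)>N(n)$, there is a unique integer valued function $\Psi_R$ on the
isomorphism classes of rationally connected varieties of dimension $\leq n$,
possibly singular and not necessarily complete, such that
\begin{enumerate}
\item $\Psi_R(\mbox{\rm point})=0$,
\item $\Psi_R(X)=\Psi_R(U)+e_R(X,U)$ for every dense open $U\subset X$, and
\item $\Psi_R(X)=\Psi_R(B)$ for every flat, projective morphism $X\to B$
whose fibres are Fano varieties with terminal singularities.
\end{enumerate}
\end{thm}

In particular $\Psi_R(\PP^n)=0$, and blowing up a smooth centre $Z$ of
codimension $\geq 2$ in a smooth variety adds $e_R(Z)$ to $\Psi_R$.
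So a rational variety knows how many times $R$ was used to build it.

\begin{cor}\label{fact.cor}
Let $X$ be a smooth, projective, rational $n$-fold and $\cg(R)>N(n)$.
In any sequence of smooth blow-ups and blow-downs leading from $\PP^n$ to $X$,
$$
\sum_{Z\ \text{\rm blown up}} e_R(Z)\ -\sum_{Z\ \text{\rm blown down onto}} e_R(Z)
\ =\ \Psi_R(X).
$$
\end{cor}

Since no completeness is needed, $\Psi_R$ also separates affine varieties.

\begin{cor}\label{susp.cor}
Let $f,g\in\CC[z_1,\dots,z_{n-1}]$ be nonzero polynomials such that the
hypersurfaces $(xy=f)$ and $(xy=g)$ in $\AF^{n+1}$ are isomorphic.
Then every irreducible component of $(f=0)$ with covering gonality $>N(n)$ is
birational to an irreducible component of $(g=0)$.
\end{cor}

Our last application is to real geometry. A {\it rational model} of a closed
manifold $M$ is a smooth, real, projective variety that is birational to
$\PP^n$ over $\RR$ and whose real locus is diffeomorphic to $M$. Two models are
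{\it isomorphic} if their real loci have isomorphic Zariski neighbourhoods.
A surface has at most one rational model \cite{bh}. For projective spaces,
this is special to dimension 2 among the even dimensions.

\begin{thm}\label{real.thm}
For every even $n\geq 4$, the manifold $\RR\PP^n$ has uncountably many
pairwise non-isomorphic rational models.
\end{thm}

\begin{say}[Centres of small gonality]
Some lower bound on $\cg(R)$ is necessary. K3 surfaces have covering
gonality 2, so $N(4)\geq 2$ by \cite{hl}. Our proof gives no explicit value
for $N(n)$, and it does not decide which centres below the bound are intrinsic.
\end{say}

\begin{say}[History of the question]
The matching of centres was studied by Lin, Shinder and Zimmermann \cite{lsz},
who proved it for surfaces over perfect fields. Lin and Shinder
\cite{ls24} turned the difference of the two lists into a homomorphism $c$ on the
group of birational self-maps and showed that it is often nonzero.
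In \cite{ls25} they prove that $c$ vanishes for complex threefolds, and they
establish the unboundedness quoted above. In their language,
(\ref{main.thm}) says that, after taking $\mrc$ of each term, all values of $c$
are supported on varieties of bounded covering gonality. We know of no earlier
general restriction of this kind in dimension $\geq 4$.

Three of the ideas below come from this circle of work. Sarkisov links and the
boundedness of Fano varieties were used to control the gonality of
contracted divisors in \cite{blz}, and for threefolds in \cite{bcdp}.
The plan of attaching a correction term to each Mori fibre space is taken from
\cite{lsz}. The splitting of $c$ into a horizontal and a vertical part is due to
\cite{ls25}. We also use the standard device of making Picard
groups constant in a family by a finite base change, as in \cite{hx}.

The main new step is to define the correction term by induction on the
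dimension of the base. As a result, we never have to examine degenerate
fibres, whose irrationality is a difficult subject \cite{bl,bq}.
\end{say}

\begin{say}[Outline of the proofs]
On a fixed function field, the rule (\ref{psi.thm}.2) determines $\Psi_R$ up
to an additive constant. A fibration with rationally connected fibres
transports a choice of this constant from the base to the total space.
This is set up in Section \ref{count.sec}, where we also check that the transport
can be done in two stages, provided that the intermediate stage has bounded degree.

We would like to fix the constant using any Mori fibre space. Two Mori fibre
spaces joined by a Sarkisov link arise from the two ends of one Fano variety $F$,
defined over the function field of a common base. In Section \ref{bound.sec} we
show that both ends have bounded degree. Hence both give the same constant as $F$.
The induction is carried out in Section \ref{link.sec}, and
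(\ref{real.thm}) is proved in Section \ref{real.sec}.
\end{say}

\section{Counting divisors}\label{count.sec}

A {\it function field} is a finitely generated extension of $\CC$. Varieties
are integral, and they are complex unless another ground field is named. A variety
over a function field $K$ is called {\it rationally connected} if it is
geometrically integral and its smooth projective models are rationally connected over
$\bar K$. This is a constructible condition in projective families,
by resolution and \cite[IV.3.11]{kol}. Terminal Fano varieties are rationally
connected \cite{zh}. A function field is called rationally connected if its complex models are.

Until the end of Section \ref{link.sec} we fix $R$ and write $e$ for $e_R$.

\begin{defn}[Counts]\label{count.defn}
A {\it count} on a function field $L$ is an integer valued function $\psi$ on the
complex varieties with function field $L$ such that
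$$
\psi(X)=\psi(U)+e(X,U)\quad\text{for every dense open } U\subset X.
$$
Here two varieties are identified if the identity of $L$ induces an isomorphism between them.
Any two varieties with function field $L$ have a common dense open subset, and
$e(X,U')=e(X,U)+e(U,U')$ for $U'\subset U\subset X$. Therefore, for any one
variety $X_0$ and any integer $m$, there is exactly one count with $\psi(X_0)=m$.
\end{defn}

\begin{say}[Transport along a fibration]\label{transport.say}
Call a morphism $\cY\to B$ {\it good} if it is flat and projective and all of its
fibres are rationally connected. In that case $G\mapsto \cY_G$ is a bijection from
the prime divisors of $B$ to the prime divisors of $\cY$ that do not dominate
$B$. By \cite{ghs}, $\mrc(\cY_G)=\mrc(G)$. Thus, for every dense open $B'\subset B$,
$$
e(\cY,\cY_{B'})=e(B,B').
\eqno{(\ref{transport.say}.1)}
$$

Let $Y$ be a projective, rationally connected variety over a function field
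$K$. It is the generic fibre of a good morphism $\cY\to B$ with $\CC(B)=K$, and any two
such morphisms agree after shrinking their bases. Let $\psi$ be a count on $K$. By
(\ref{transport.say}.1), there is a unique count $\psi^Y$ on $K(Y)$ such that
$$
\psi^Y(\cY)=\psi(B)
$$
holds for all of them. Note that $\psi^Y$ depends on the $K$-variety $Y$, not only
on its function field.
\end{say}

We say that a $K$-variety is {\it $D$-small} if it is birational to a closed
subvariety of degree $\leq D$ of some $\PP^r_K$. It need not be geometrically irreducible.

\begin{lem}\label{small.lem}
Let $B$ be a rationally connected variety and $E\to B$ a dominant morphism whose
generic fibre is $D$-small. If $\cg(R)>D$, then $e(E)=0$.
\end{lem}

\begin{proof}
We may assume that $B$ is smooth and projective and that $E\subset B\times \PP^r$
has general fibres of degree $\leq D$. Assume that there is a dominant map
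$\pi\colon E\map R$. Let $x\in E$ be a very general point and $b\in B$ its image.

Suppose first that $\pi$ is not constant on the component of $E_b$ through $x$.
A general linear curve section of $E_b$ through $x$ then has a component through $x$ that is not
contracted by $\pi$. Its degree, hence also its gonality, is at most $D$.

Otherwise $\pi$ factors through the normalization $\tilde B$ of $B$ in the
algebraic closure of $\CC(B)$ in $\CC(E)$. The degree of $\tilde B\to B$ is at most $D$,
and $\dim B\geq \dim R>0$. Take a rational curve through $b$ with general tangent
direction. Its preimage in $\tilde B$ has a component through the image of $x$. This curve has gonality
$\leq D$ and it is not contracted by $\tilde B\map R$.

The image of a curve under a nonconstant map has no larger gonality than the curve itself. In both cases we
get $\cg(R)\leq D$, a contradiction.
\end{proof}

\begin{defn}\label{bounded.defn}
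Let $F$ be a projective, rationally connected variety over $K$. Let $K\subset K'\subset K(F)$ be an
intermediate field and $Y$ a projective, rationally connected $K'$-variety
with function field $K(F)$. The pair $(K',Y)$ is {\it $D$-bounded on $F$} if there are
\begin{enumerate}
\item a closed subvariety $T\subset \PP^r_K$ of degree $\leq D$ with $K(T)=K'$,
\item a dense open $T^0\subset T$ and a good morphism $Y^0\to T^0$ with generic fibre $Y$, and
\item a common dense open subset $U$ of $F$ and $Y^0$,
\end{enumerate}
such that all irreducible components of $T\setminus T^0$, $F\setminus U$ and
$Y^0\setminus U$ are $D$-small.

Since $F$ dominates $T$, the $K$-variety $T$ is rationally connected.
\end{defn}

\begin{lem}\label{stages.lem}
In the situation of (\ref{bounded.defn}), assume that $K$ is rationally connected and
that $\cg(R)>D$. Then $\psi^F=(\psi^T)^Y$ for every count $\psi$ on $K$.
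\end{lem}

\begin{proof}
Spread everything out over a variety $B$ with function field $K$. After shrinking $B$, we have good
morphisms $\cF\to B$, $\cT\to B$ and $\cY\to\cT^0$, and a common open subset
$\cU$ of $\cF$ and $\cY$. We may also assume that every component of $\cT\setminus \cT^0$, $\cF\setminus\cU$ and
$\cY\setminus \cU$ dominates $B$. By (\ref{small.lem}), $e$ vanishes on these components.
Writing $\psi'=(\psi^T)^Y$, we obtain
$$
\psi'(\cF)=\psi'(\cU)=\psi'(\cY)=\psi^T(\cT^0)=\psi^T(\cT)=\psi(B)=\psi^F(\cF).
$$
Two counts that agree on one variety are equal.
\end{proof}

\section{Bounded Mori structures}\label{bound.sec}

We use the minimal model program over a function field $K$. It is obtained from the
relative program of \cite{bchm} by passing to generic fibres. The rank of
$\Cl(F)_\QQ$ is denoted by $\rho(F)$. Here divisors are taken over the ground field,
not over its algebraic closure.

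\begin{defn}
A {\it Mori fibre} over a field is a geometrically integral, terminal Fano variety $Y$ with
$\dim Y>0$ and $\rho(Y)=1$. Such a $Y$ is $\QQ$-factorial.

Let $F$ be a normal, projective, rationally connected variety over $K$. A
{\it Mori structure} on $F$ is a pair $(K',Y)$, where $K\subset K'\subset K(F)$ and $Y$ is a Mori fibre over $K'$
with function field $K(F)$, such that every prime divisor of $Y$, viewed as a
valuation, is a prime divisor of $F$.

Discarding the other prime divisors of $F$ gives a surjection
$\Cl(F)_\QQ\to \Cl(Y)_\QQ$. Its kernel is called the {\it kernel} of the Mori structure.
\end{defn}

\begin{lem}\label{mori.lem}
Let $F$ be as above, with $\dim F>0$.
\begin{enumerate}
\item If $F$ is smooth, it has a Mori structure.
\item A Mori structure on $F$ is determined by its kernel.
\item If $F$ is a terminal Fano variety with $\rho(F)\leq 2$, it has exactly $\rho(F)$ Mori structures.
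\end{enumerate}
\end{lem}

\begin{proof}
For (1), run a minimal model program. It ends with a Mori fibre space
\cite[1.3.3]{bchm}, and we take its generic fibre.

A prime divisor of $F$ is discarded iff its class lies in the kernel, since the
other ones have positive degree on $Y$. So the kernel determines the set of prime
divisors of $Y$. The intersection of their valuation rings is $K'$. Two Fano varieties over $K'$
with the same prime divisors have the same anticanonical ring. This proves (2).

The kernel is spanned by the discarded divisors, and the effective cone of $F$ lies on one side of it.
If $\rho(F)=1$, the kernel is zero and $(K,F)$ is the only Mori structure.
If $\rho(F)=2$, the kernel is spanned by an edge of the effective cone, so there are at most two.

It remains to construct two when $\rho(F)=2$. A small $\QQ$-factorialization of $F$ is a terminal Mori dream
space \cite[1.3.2]{bchm}, and $-K_F$ lies in the interior of its movable cone. Move
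from $-K_F$ to one of the two edges of the movable cone. The walls that we cross are flops and flips, so
the singularities stay terminal. At the edge we find a contraction that is negative for the canonical class. It is either a
Mori fibration or a divisorial contraction onto a Mori fibre. Both give Mori
structures, whose kernel is the edge of the effective cone on the side that we chose.
\end{proof}

\begin{prop}\label{bound.prop}
For every $n,D$ there is a $D'$ with the following properties. Let $K$ be a function field and
$F\subset\PP^r_K$ a closed, rationally connected subvariety of degree $\leq D$ with $0<\dim F\leq n$.
\begin{enumerate}
\item There is a pair $(K',Y)$ that is $D'$-bounded on $F$, where $Y$ is a Mori fibre.
\item If $F$ is a terminal Fano variety, embedded by a multiple of $-K_F$,
and $\rho(F)\leq 2$, then all Mori structures on $F$ are $D'$-bounded.
\end{enumerate}
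\end{prop}

The idea is to construct Mori structures on the generic member of a family and then
specialize them. The difficulty is that $\rho$ may jump under specialization, since the Galois
action on the Picard group can become smaller. However, only finitely many Galois actions can occur.

\begin{say}[Proof of (\ref{bound.prop})]
Replacing $\PP^r$ by the span of $F$, we may assume that $r<n+D$. Then $F$ is the fibre
over a $K$-point of a finite type part of a Hilbert scheme. By Noetherian
induction, it is enough to treat the following situation. We have a variety $S$ and a flat family
$\cF\subset S\times\PP^r$ with rationally connected fibres, and we look for one $D'$ that works for all
$K$-points of a dense open subset of $S$, for all $K$. We shrink $S$ freely.

\medskip\noindent{\it Step 1: Picard groups.}
We may assume that $S$ is smooth, that either all fibres or none are normal, and that there is a resolution
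$\tilde\cF\to \cF$ that is smooth over $S$ and restricts to a resolution of every fibre.
The fibres of $\tilde\cF$ have $H^1(\cO)=H^2(\cO)=0$. Hence their geometric Picard groups, tensored with $\QQ$,
equal their second cohomology and form a local system $\Lambda$. Its monodromy is finite, since finitely many
divisors on the geometric generic fibre span $\Lambda$.

After shrinking $S$, choose a connected, finite, \'etale Galois cover $\tilde S\to S$, with group $\Gamma$, over which
these divisors and all geometric exceptional divisors of the generic fibre are defined.
We may assume that the latter specialize bijectively to the exceptional divisors of
every geometric fibre.

For a subgroup $H\subset\Gamma$ set $S_H=\tilde S/H$. Let $F_H$ and $\tilde F_H$ be the generic
fibres of the two families pulled back to $S_H$. Every $K$-point of $S$ lifts to a $K$-point $s$
of some $S_H$ such that the preimage of $s$ in $\tilde S$ is connected. Below we consider only such points $s$.
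For them, the Galois group of $K$ acts on $\Lambda$ through all of $H$. Therefore specialization gives an isomorphism
$$
\Pic(\tilde F_H)_\QQ=\Lambda^H=\Pic(\tilde F_s)_\QQ,
\eqno{(\ref{bound.prop}.3)}
$$
which matches the exceptional divisors, the canonical classes and the hyperplane classes.

Suppose that $F_s$ satisfies the assumptions of (2). Then on $\tilde F_s$ the canonical class is a negative multiple of the
hyperplane class plus a combination of all the exceptional divisors with positive coefficients. By (\ref{bound.prop}.3) the same holds on $\tilde F_H$.
Thus $F_H$ is a terminal Fano variety and $\rho(F_H)=\rho(F_s)$.

\medskip\noindent{\it Step 2: Specialization.}
For each $H$, pick one Mori structure on $\tilde F_H$. If $F_H$ is a terminal Fano variety with $\rho(F_H)\leq 2$,
pick in addition all Mori structures on $F_H$. They are also Mori structures on $\tilde F_H$.
By (\ref{mori.lem}) this is a finite list. Let $(K',Y)$ be one of its members.

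Choose a projective $\cT\to S_H$ with function field $K'$, a dense open $\cT^0\subset \cT$, and a good morphism
$\cY\to\cT^0$ with generic fibre $Y$, all of whose fibres are terminal Fano varieties.
The birational map $\cY\map \tilde\cF\times_SS_H$ is a local isomorphism at all codimension 1 points of $Y$.
After shrinking $\cT^0$, it restricts to an open immersion on an open set $\cY'\subset\cY$ that is smooth over $\cT^0$ and whose
complement has codimension $\geq 2$ in every fibre of $\cY\to\cT^0$.
If $(K',Y)$ is a Mori structure on $F_H$, we arrange that $\cY'$ is an open subset of $\cF\times_SS_H$ as well.

Let $A_1,\dots,A_m$ be line bundles on $\tilde\cF\times_SS_H$ that span $\Lambda^H$. Since $\rho(Y)=1$, after shrinking
$\cT^0$ again there are rational numbers $a_i$ such that
$$
A_i|_{\cY'}\sim_\QQ a_iK_{\cY'/\cT^0}.
\eqno{(\ref{bound.prop}.4)}
$$
Let $\cU\subset\cY'$ be the open set where $\tilde\cF\to\cF$ is an isomorphism. Shrink $S$ so that, for all members of our list,
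the fibres of $\cT\to S_H$ are geometrically integral and $\cU\to S_H$ is surjective.

Now let $s$ be a $K$-point as in Step 1 and let $Y_s$ be the generic fibre of $\cY_s\to\cT^0_s$.
It is a terminal Fano variety over $K(\cT_s)$ with function field $K(F_s)$. All of its prime divisors meet $\cY'_s$,
so they are prime divisors of $\tilde F_s$. Thus $\Pic(\tilde F_s)_\QQ\to\Cl(Y_s)_\QQ$ is surjective.
By (\ref{bound.prop}.3--4), it is given by $A_i\mapsto a_iK_{Y_s}$. We conclude that $\rho(Y_s)=1$, and that
$\bigl(K(\cT_s),Y_s\bigr)$ is a Mori structure on $\tilde F_s$ with the same kernel as $(K',Y)$.
If we started with a Mori structure on $F_H$, it is a Mori structure on $F_s$.

\medskip\noindent{\it Step 3: Degrees.}
The schemes $\cT_s$, $\cT_s\setminus\cT^0_s$, $F_s\setminus \cU_s$ and $\cY_s\setminus\cU_s$ are fibres of
finitely many quasi-projective morphisms. So the degrees of their irreducible components, in fixed projective embeddings, are bounded
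by some $D'$ that does not depend on $K$ or $s$. Hence all the pairs constructed in Step 2 are $D'$-bounded on $F_s$.
This proves (1).

In case (2), the $\rho(F_H)=\rho(F_s)$ Mori structures on $F_H$ specialize to Mori structures on $F_s$ with
distinct kernels. By (\ref{mori.lem}.3), there are no others. \qed
\end{say}

\section{Sarkisov links}\label{link.sec}

\begin{say}[Results that we use]\label{quoted.say}
A {\it Mori fibre space} is a contraction $X\to B$ of normal, projective varieties such that $X$ is $\QQ$-factorial
and terminal, $\dim B<\dim X$, $-K_X$ is relatively ample and the relative Picard number is 1.
Its generic fibre is a Mori fibre.

\medskip
(\ref{quoted.say}.1) Terminal Fano varieties of dimension $\leq n$ form a bounded family \cite[Thm.~1.1]{bir}.
Thus there is a $D_0=D_0(n)$ such that each of them, over any field of characteristic 0, is embedded by a multiple of its anticanonical class
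with degree $\leq D_0$.

\medskip
(\ref{quoted.say}.2) Every birational map between Mori fibre spaces is a composite of Sarkisov links and isomorphisms of Mori fibre spaces \cite{hm}.
We need the form of this given in \cite[Def.~3.1 and Thm.~4.28]{blz}. For each link between $X_1\to B_1$ and $X_2\to B_2$ there is a
{\it rank 2 fibration} $W\to B$, with birational contractions $W\map X_i$ and morphisms $B_i\to B$, compatible with the link
and with the maps to $B$. Here $W\to B$ is a contraction with $\dim B<\dim W$, the variety $W$ is a $\QQ$-factorial Mori dream space over $B$ of
relative Picard number 2, and $-K_W$ is big over $B$. Moreover, $W$ is terminal, and so is the output of the $\Delta$-minimal model program
of $W$ over $B$, for every divisor $\Delta$.
\end{say}

\begin{lem}\label{link.lem}
For a link as in (\ref{quoted.say}.2), let $K=\CC(B)$, $K_i=\CC(B_i)$, and let $Y_i$ be the generic fibre of $X_i\to B_i$.
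There is a terminal Fano variety $F$ over $K$ with $\rho(F)\leq 2$ on which $(K_1,Y_1)$ and $(K_2,Y_2)$ are Mori structures.
\end{lem}

\begin{proof}
Let $W\map \bar W$ be the ample model of $-K_W$ over $B$. A divisor contracted by this map has discrepancy $\leq 0$ over $\bar W$.
If there were one, then, the relative Picard number being 2, $\bar W$ would be the output of the $(-K_W)$-program followed by at most one divisorial contraction.
So it would be $\QQ$-factorial and the output of a minimal model program of $W$ over $B$, hence terminal. This is a contradiction.

Thus $W\map\bar W$ contracts no divisor. The output of the $(-K_W)$-program is terminal and maps to $\bar W$ by a small
morphism, so $\bar W$ is terminal. Let $F$ be the generic fibre of $\bar W\to B$. It is a terminal Fano variety with $\rho(F)\leq 2$,
and its prime divisors are the prime divisors of $W$ that dominate $B$. Every prime divisor of $Y_i$ is one of these, since $W\map X_i$ is a birational contraction.
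\end{proof}

\begin{lem}\label{spread.lem}
Every Mori fibre $Y$ over a function field $K$ is the generic fibre of a Mori fibre space $X\to B$ with $\CC(B)=K$.
\end{lem}

\begin{proof}
Choose a morphism $X_0\to B_0$ of normal, projective varieties with generic fibre $Y$. Let $X_1\to X_0$ be a relative minimal model
of a resolution of $X_0$. Since $Y$ is terminal and $\QQ$-factorial, the generic fibre of $X_1\to B_0$ is still $Y$.
Now run a minimal model program for $X_1$ over $B_0$. It ends with a Mori fibre space $X\to B$ over $B_0$.
Since $\rho(Y)=1$, the birational steps do not change $Y$, and the last step contracts $Y$ to a point.
\end{proof}

We can now construct the counts. In order to run the induction, we have to allow all fibrations of bounded degree, not only the Fano ones.

\begin{prop}\label{ind.prop}
For every $n,D$ there is an $N(n,D)$ with the following property. If $\cg(R)>N(n,D)$, then one can
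choose a count $\Psi_L$ on every rationally connected function field $L$ of transcendence degree $\leq n$, such that $\Psi_\CC=0$ and
$$
\Psi_L=(\Psi_K)^F
$$
whenever $\CC\subset K\subset L$, $L=K(F)$ and $F$ is either
\begin{enumerate}
\item a Mori fibre over $K$, or
\item a closed, rationally connected subvariety of some $\PP^r_K$ of degree $\leq D$.
\end{enumerate}
These counts are unique and are preserved by all $\CC$-isomorphisms of fields.
\end{prop}

\begin{proof}
By (\ref{mori.lem}.1), every $L\neq\CC$ is the function field of some Mori fibre. So uniqueness follows from (1) by induction on the
transcendence degree, and so does the invariance under isomorphisms.

For existence we use induction on $n$, the case $n=0$ being trivial. Let $D'\geq D$ be a bound given by (\ref{bound.prop}) for
dimension $n$ and degree $\max\{D,D_0(n)\}$. Set
$$
N(n,D)=\max\bigl\{D',\ N(n-1,D')\bigr\}.
$$
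Then the counts are already defined in transcendence degree $<n$, and there they satisfy (2) up to degree $D'$.

Let $L$ have transcendence degree $n$. Assume that $L=K(F)$ and that $(K',Y)$ is $D'$-bounded on $F$, with $\dim Y>0$.
Let $T$ be as in (\ref{bounded.defn}). Both $K$ and $K'$ are rationally connected of transcendence degree $<n$, and $\deg T\leq D'$.
So $\Psi_{K'}=(\Psi_K)^T$ by induction, and (\ref{stages.lem}) gives
$$
(\Psi_{K'})^Y=(\Psi_K)^F.
\eqno{(\ref{ind.prop}.3)}
$$

We claim that the count $(\Psi_{K_1})^{Y_1}$ is the same for all Mori fibres $Y_1/K_1$ with function field $L$.
By (\ref{spread.lem}) and (\ref{quoted.say}.2), it is enough to compare the generic fibres $Y_1/K_1$ and $Y_2/K_2$ of the two sides of a Sarkisov link.
Let $F/K$ be the Fano variety of (\ref{link.lem}). By (\ref{quoted.say}.1) and (\ref{bound.prop}.2), both $(K_i,Y_i)$ are
$D'$-bounded on $F$. Applying (\ref{ind.prop}.3) twice, we get
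$$
(\Psi_{K_1})^{Y_1}=(\Psi_K)^F=(\Psi_{K_2})^{Y_2}.
$$
This proves the claim. Define $\Psi_L$ to be the common value. Then (1) holds.

Finally, let $F$ be as in (2). If $\dim F=0$, then $K=L$ and there is nothing to prove. Otherwise (\ref{bound.prop}.1) gives a Mori fibre $Y/K'$ that is $D'$-bounded
on $F$. By (\ref{ind.prop}.3), $(\Psi_K)^F=(\Psi_{K'})^Y=\Psi_L$.
\end{proof}

\begin{say}[Proof of (\ref{psi.thm})]
Set $N(n)=N\bigl(n,D_0(n)\bigr)$ and $\Psi_R(X)=\Psi_{\CC(X)}(X)$. By the last sentence of (\ref{ind.prop}), this depends
only on the isomorphism class of $X$. Properties (1) and (2) are clear. In (3), the morphism $X\to B$ is good and its generic fibre has an embedding of degree $\leq D_0(n)$.
So (3) follows from (\ref{ind.prop}.2).

Every rationally connected variety of positive dimension is birational to the total space of a fibration as in (3) with a lower dimensional base.
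This gives uniqueness. \qed
\end{say}

\begin{say}[Proof of (\ref{main.thm}), (\ref{fact.cor}) and (\ref{susp.cor})]\label{cor.proofs}
Let $\phi\colon X\map X'$ be a birational map of normal, projective, rationally connected $n$-folds, and let $U\cong U'$ be the largest open
sets on which it is an isomorphism. The divisors in $X\setminus U$ are those contracted by $\phi$, and the divisors in $X'\setminus U'$ are those contracted by $\phi^{-1}$.
Since $\Psi_R(U)=\Psi_R(U')$,
$$
\Psi_R(X)-\Psi_R(X')=e_R(X,U)-e_R(X',U').
\eqno{(\ref{cor.proofs}.1)}
$$
For $X=X'$ this is (\ref{main.thm}). Applying it to each step of a factorization gives (\ref{fact.cor}).

In the hypersurface $(xy=f)$, the open set $(x\neq 0)$ is isomorphic to $(\AF^1\setminus\{0\})\times\AF^{n-1}$, and its
complement is $(f=0)\times\AF^1$. If $(xy=f)\cong(xy=g)$, then $\sum e_R(Z)$ therefore has the same value whether $Z$ runs over the components of $(f=0)$ or of $(g=0)$.
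Take $R$ to be the given component of $(f=0)$. It is not uniruled, so the sum is positive. Thus $\mrc(Z)$ is birational to $R$ for some component $Z$ of $(g=0)$.
Since $\dim Z=\dim R$, this proves (\ref{susp.cor}). \qed
\end{say}

\section{Real projective spaces}\label{real.sec}

\begin{say}[The models]
Write $n=2k$ with $k\geq 2$. Let $P$ be $\PP^k\times\PP^k$ with the real structure $(z,w)\mapsto(\bar w,\bar z)$.
It is rational over $\RR$ and $P(\RR)=\CC\PP^k$.

For a form $s$ of bidegree $(a+1,a)$, set $s^*(z,w)=\overline{s(\bar w,\bar z)}$. Then
$$
C_s:=(s=s^*=0)\subset P
$$
is defined over $\RR$. We take $s$ to be general and close to $z_0\bigl(\sum z_iw_i\bigr)^a$.
The pairs $(s,s^*)$ are Zariski dense among all pairs of forms of these bidegrees, so $C_s$ is smooth and connected, of dimension $n-2$.
Its real locus is isotopic to the hyperplane $(z_0=0)\subset\CC\PP^k$.

Let $X_s$ be the blow-up of $P$ along $C_s$. Its real locus is the real blow-up of $\CC\PP^k$ along a hyperplane.
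This is $\RR\PP^n$, the blow-down being
$$
\RR\PP^n\to\CC\PP^k,\qquad (t:v)\mapsto (t:v)\quad\text{for } t\in\RR,\ v\in\CC^k.
$$
So $X_s$ is a rational model of $\RR\PP^n$.

The canonical bundle of $C_s$ is $\cO(2a-k,2a-k)$. If the canonical bundle of a smooth, projective variety is $p$-very ample,
its covering gonality is at least $p+2$ \cite[Thm.~1.10]{bdelu}. Fix $a\geq k+3$ large enough that $\cg(C_s)>N(n)$.
\end{say}

\begin{lem}\label{forms.lem}
Every isomorphism $C_s\to C_{s'}$ over $\CC$ extends to $\PP^k\times\PP^k$. Every real form of the complex variety $C_s$ has a real point.
\end{lem}

\begin{proof}
By the Lefschetz theorem $C_s$ is simply connected, so $\cO(1,1)$ is determined by the canonical bundle. The Koszul resolution
shows that the Segre embedding of $C_s$ is given by the complete linear system $|\cO(1,1)|$, and that every quadric containing $C_s$
contains the Segre variety. The latter is cut out by quadrics. This proves the first claim.

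In the same way, an antiholomorphic involution $\tau$ of $C_s$ extends to one of $\PP^k\times\PP^k$. The Koszul resolution also shows
that $(s=0)$ and $(s^*=0)$ are the only hypersurfaces of their bidegrees that contain $C_s$.

If $\tau$ swaps the two factors, it swaps these hypersurfaces. Its fixed locus is a copy of $\CC\PP^k$, on which $s$ is a section of a
complex line bundle of degree $\pm1$. Such a section has a zero, and this is a fixed point in $C_s$.

If $\tau$ preserves the factors, it preserves both hypersurfaces. Their classes generate $\Pic(\PP^k\times\PP^k)/2$. Hence the obstruction
map from the Picard group to the Brauer group of $\RR$ vanishes, and the fixed locus of $\tau$ is $\RR\PP^k\times\RR\PP^k$. Let $x,y$ be the standard generators
of its cohomology ring modulo 2. Then
$$
\bigl((a+1)x+ay\bigr)\bigl(ax+(a+1)y\bigr)=xy\neq0,
$$
so $s$ and $s^*$ have a common zero on it.
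\end{proof}

\begin{say}[Proof of (\ref{real.thm})]
Let $\phi\colon X_s\map X_{s'}$ be a real birational map that restricts to an isomorphism between Zariski neighbourhoods of the real loci.
Take $R=C_s$. Then
$$
\Psi_R(X_s)-\Psi_R(X_{s'})=1-e_R(C_{s'}).
$$
We show that the left hand side is even. By (\ref{cor.proofs}.1), it is enough to show that each of $\phi$ and $\phi^{-1}$ contracts an even number of complex
divisors $E$ with $e_R(E)=1$. Since $R$ is defined over $\RR$, complex conjugation permutes these divisors.

Assume that one of them, say $E$, is defined over $\RR$. It is exceptional over a smooth real variety, so by Abhyankar's theorem
\cite[VI.1.2]{kol} it is birational over $\RR$ to a product $Z\times\PP^1$. Then $\mrc(Z_\CC)$ is birational to $R$ and $\dim Z=\dim R$, so $Z_\CC$ is birational to $R$.
Thus the canonical model of $Z$ is a real form of $C_s$. By (\ref{forms.lem}) it has a real point, and it is smooth. Hence real points are Zariski dense in $Z$ and in $E$.
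This is impossible, since $\phi$ and $\phi^{-1}$ are local isomorphisms at all real points.
So conjugation acts freely on our divisors and their number is even.

Therefore $e_R(C_{s'})=1$. That is, $C_s$ and $C_{s'}$ are birational over $\CC$. They have ample canonical bundles, so they are isomorphic.
By (\ref{forms.lem}), the hypersurface $(s'=0)$ then lies in the $\Aut(\PP^k\times\PP^k)$-orbit of $(s=0)$ or of $(s^*=0)$.
These orbits have dimension at most $2k(k+2)$, which is less than the dimension of $|\cO(a+1,a)|$. Countably many of them cannot
cover an open set, so the $X_s$ fall into uncountably many isomorphism classes. \qed
\end{say}

\end{document}
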